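\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[vmargin=1in,hmargin=1.25in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
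\newcommand{\F}{\mathbb{F}}
\newcommand{\CH}{\widetilde{\HH}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\oG}{\overline{\Gamma}}
\newcommand{\ophi}{\overline{\phi}}
\newcommand{\p}[1]{\medskip\noindent{\bf #1.}}

\title{On the high dimensional completed cohomology of congruence subgroups of $\SL_n(\Z)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Let $\Gamma$ be a finite-index subgroup of $\SL_n(\Z)$. Calegari--Emerton conjectured that every mod-$p$ cohomology class of $\Gamma$ of degree greater than $n^2/4$ dies in the $p$-adic congruence tower. For $p=2$ and $p=3$, we prove this for all $\Gamma$ in the top $\lfloor (n+1)/6 \rfloor$ degrees. We deduce that the mod-$p$ Betti numbers of the tower grow sublinearly, with a power saving, in these degrees and in all degrees up to about $7n/6$. Sublinear growth was known in degrees below the rank $n-1$. For an arbitrary prime $p$, we reduce both statements to a single statement about $\SL_3(\Z)$.
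\end{abstract}

\tableofcontents

\section{Introduction}
\label{section:introduction}

For $N \geq 1$, let $\Gamma_n(N)$ be the kernel of $\SL_n(\Z) \to \SL_n(\Z/N)$. By Borel--Serre \cite{BS}, these groups have virtual cohomological dimension $\binom{n}{2}$, and they have a lot of cohomology in that degree. Lee--Szczarba \cite{LS} computed it for $N=3$. Miller--Patzt--Putman \cite{MPP} computed it for $N=5$ and found large lower bounds for all odd prime levels.

Upper bounds are harder. Over $\Q$ one can use automorphic forms, as in Deng's recent proof \cite{Deng} of the Church--Farb--Putman vanishing conjecture. Automorphic forms do not see torsion, however, and the combinatorial methods that do see it have so far needed the level to be small. This paper proves vanishing theorems and upper bounds with torsion coefficients, in a range of degrees that does not depend on the level.

\p{Completed cohomology}
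Fix a prime $p$ and a finite-index subgroup $\Gamma$ of $\SL_n(\Z)$. Set $\Gamma(p^r) = \Gamma \cap \Gamma_n(p^r)$. The {\em completed cohomology} and {\em completed homology} of $\Gamma$ are
\[\CH^i(\Gamma;\F_p) = \varinjlim_r \HH^i(\Gamma(p^r);\F_p) \quad \text{and} \quad \CH_i(\Gamma;\Z_p) = \varprojlim_r \HH_i(\Gamma(p^r);\Z_p).\]
They depend on the part of the level of $\Gamma$ that is prime to $p$, which is called the {\em tame level}. The following is part of the main conjecture in \cite{CE}.

\begin{conjecture}[Calegari--Emerton]
\label{conjecture:ce}
We have $\CH^i(\Gamma;\F_p) = 0$ for $i > \lfloor n^2/4 \rfloor$.
\end{conjecture}

Vanishing theorems of this kind are known for many Shimura varieties, by work of Scholze \cite{Scholze} and Hansen--Johansson \cite{HJ}. Their proofs use $p$-adic geometry, which is not available for the locally symmetric spaces of $\SL_n(\Z)$ when $n \geq 3$. Our main theorem proves Conjecture \ref{conjecture:ce} for two primes, in a range of degrees that grows linearly with $n$.

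\begin{maintheorem}
\label{theorem:main}
Let $p \in \{2,3\}$, let $n \geq 2$, and set $c = \lfloor (n+1)/6 \rfloor$. For every finite-index subgroup $\Gamma$ of $\SL_n(\Z)$, we have
\[\CH^i(\Gamma;\F_p) = 0 \quad \text{and} \quad \CH_i(\Gamma;\Z_p) = 0 \qquad \text{for $i > \tbinom{n}{2} - c$}.\]
\end{maintheorem}

\begin{remark}
For $n \geq 3$, the vanishing of the single group $\CH_{\binom{n}{2}}(\Gamma;\Z_p)$ follows from the bounds on rational Betti numbers in \cite{CEBounds}. Those bounds do not give the statement over $\F_p$, even in the top degree.
\end{remark}

\p{Growth of Betti numbers}
The Betti numbers of $\Gamma(p^r)$ are at most a constant times its index. For $n \geq 3$ the rational ones grow sublinearly, and the conjectures in \cite{CE} predict the same over $\F_p$. Abert--Bergeron--Fr\k{a}czyk--Gaboriau \cite{ABFG} proved sublinear growth over every field in degrees $i \leq n-2$. Their method uses the connectivity of the Tits building, so it stops just below the rank $n-1$. The following theorem passes that barrier for all $n \geq 5$.

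\begin{maintheorem}
\label{theorem:growth}
Let $p$, $n$, $c$ and $\Gamma$ be as in Theorem \ref{theorem:main}. If $i \leq n-2+c$ or $i > \binom{n}{2}-c$, then
\[\dim \HH_i(\Gamma(p^r);\F_p) = O\left([\Gamma:\Gamma(p^r)]^{\,1-\frac{1}{n^2-1}}\right) \qquad \text{as $r \to \infty$}.\]
\end{maintheorem}

\p{Other primes}
Most of our argument works for all $p$. It shows that one vanishing statement, in one rank and at tame level one, implies all of the above.

\begin{maintheorem}
\label{theorem:reduction}
Let $p$ be any prime. Assume that $\CH^{\binom{m}{2}}(\SL_m(\Z);\F_p) = 0$ for some $m \geq 3$. Then the conclusions of Theorems \ref{theorem:main} and \ref{theorem:growth} hold for $p$, for all $n$ and $\Gamma$, with $c = \lfloor (n+1)/(2m) \rfloor$.
\end{maintheorem}

Theorems \ref{theorem:main} and \ref{theorem:growth} follow from this together with a calculation in rank three.

\begin{proposition}
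\label{proposition:rankthree}
For $p \in \{2,3\}$, we have $\CH^3(\SL_3(\Z);\F_p) = 0$.
\end{proposition}

\p{What we do not prove}
Conjecture \ref{conjecture:ce} predicts that the hypothesis of Theorem \ref{theorem:reduction} always holds with $m=3$, but we have not verified it for any $p \geq 5$. The conjecture also predicts a quadratic range of degrees, and our range is only linear.

\p{The method}
By Borel--Serre duality, the high dimensional cohomology of $\Gamma$ is low dimensional homology with coefficients in the Steinberg module. Miller--Nagpal--Patzt \cite{MNP} proved that the Steinberg modules of a field form a Koszul monoid. They used this to spread vanishing in degree zero to a linear range of degrees, and we follow the same strategy. For $\SL_n(\Z)$, one would like to use Koszulness over $\Z$. That is equivalent to Rognes' connectivity conjecture, which is open for $\Z$ and false for several other Euclidean number rings \cite{BMP}.

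We use Koszulness over $\Q$ instead. A rational splitting of $\Q^n$ need not split $\Z^n$, so its stabilizer can have any level. We therefore need vanishing in degree zero in one fixed rank, at all tame levels at once. The main new step, Proposition \ref{proposition:tame}, obtains this by exchanging tame level for level at $p$, which completed cohomology does not see.

That step has two ingredients. One is a lemma on fixed vectors, proved by Bernstein--Zelevinsky's method of restricting to a mirabolic subgroup \cite{BZ}. The other is Vaserstein's theorem on $\SL_2(\Z[1/p])$. Church--Farb--Putman \cite{CFP} earlier used Vaserstein's theorem in a similar way, to connect complexes of bases that satisfy a congruence condition.

\p{Outline}
After some preliminaries in \S \ref{section:preliminaries}, we remove the tame level in \S \ref{section:tame} and prove Theorem \ref{theorem:reduction} in \S \ref{section:range}. Proposition \ref{proposition:rankthree} is proved by hand in \S \ref{section:rankthree}, which is independent of \S \ref{section:tame} and \S \ref{section:range}.

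\section{Preliminaries}
\label{section:preliminaries}

Throughout the paper, $p$ is a prime and $k$ is an algebraic closure of $\F_p$. Modules and tensor products are over $k$ unless we say otherwise. We write $E_{ij}$ for a matrix unit and $e_{ij}(a) = 1 + aE_{ij}$ for an elementary matrix.

\subsection{The Steinberg module}

Let $V$ be a $\Q$-vector space of dimension $n$. The {\em Steinberg module} $\St(V)$ is the reduced homology in degree $n-2$ of the Tits building of $V$, with coefficients in $k$. We set $\St(0) = k$ and $\St_n = \St(\Q^n)$. A basis of $V$ determines an {\em apartment class} $[v_1,\ldots,v_n] \in \St(V)$. This class depends only on the lines $\langle v_i \rangle$, and permuting them multiplies it by the sign of the permutation. We use the following facts.
\begin{itemize}
\item Concatenating apartment classes gives a well-defined, associative, equivariant product $\St(V) \otimes \St(W) \to \St(V \oplus W)$; see \cite{MNP}.
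\item If $n=2$, then $\St(V)$ is the module of degree zero divisors on the set of lines, and $[v,w] = \langle w \rangle - \langle v \rangle$. We use this notation for parallel vectors as well.
\item (Ash--Rudolph \cite{AR}) The classes of bases of $\Z^n$ span $\St_n$.
\item (Borel--Serre \cite{BS}) A torsion-free finite-index subgroup $\Gamma$ of $\SL_n(\Z)$ has a finite classifying space. For all $k[\Gamma]$-modules $M$, there are natural isomorphisms
\begin{equation}
\label{eqn:duality}
\HH^{\binom{n}{2}-j}(\Gamma;M) \cong \HH_j(\Gamma;\St_n \otimes M).
\end{equation}
\end{itemize}

\subsection{Homology at infinite level}

A subgroup $\Gamma$ of $\SL(V)$ is {\em arithmetic} if it is commensurable with the stabilizer of a lattice. Its closure $\oG$ in $\SL(V \otimes_{\Q} \Q_p)$ is then compact. For a profinite group $K$, let $C(K)$ be the module of locally constant functions $K \to k$, with $K$ acting by left translation.

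\begin{definition}
For an arithmetic group $\Gamma$ and a $k[\Gamma]$-module $M$, set
\[\cH_j(\Gamma;M) = \HH_j(\Gamma;M \otimes C(\oG)).\]
\end{definition}

\begin{lemma}
\label{lemma:basic}
The following hold.
\begin{enumerate}
\item[(a)] Let $H$ be a closed subgroup of a profinite group $K$. As an $H$-module, $C(K)$ is a nonzero direct sum of copies of $C(H)$.
\item[(b)] Let $\Gamma$ be arithmetic and let $K'$ be an open subgroup of $\oG$. Then $\cH_j(\Gamma;M) \cong \cH_j(\Gamma \cap K';M)$.
\item[(c)] Let $K = \SL_n(\Z_p)$. A nontrivial unipotent element of $K$ fixes no nonzero vector of the dual module $C(K)^{\ast}$.
\item[(d)] If $\Gamma$ has finite index in $\SL_n(\Z)$, then $\CH^{\binom{n}{2}-j}(\Gamma;\F_p) \otimes_{\F_p} k \cong \cH_j(\Gamma;\St_n)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The map $K \to H \backslash K$ has a continuous section, so $C(K) \cong C(H) \otimes C(H \backslash K)$. This gives (a). In (b), density of $\Gamma$ implies that $\Gamma \cap K'$ is dense in $K'$ and that $C(\oG)$ is induced from the $(\Gamma \cap K')$-module $C(K')$. Now apply Shapiro's lemma.

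For (c), we must show that $u-1$ is surjective on $C(K)$ for each nontrivial unipotent $u$. The closure of $\langle u \rangle$ is $\Z_p$, so by (a) it is enough to treat the difference operator on $C(\Z_p)$. In characteristic $p$, the partial sums of a function of period $p^r$ have period $p^{r+1}$, so this operator is surjective.

In (d), neither side changes if we replace $\Gamma$ by the torsion-free group $\Gamma(p^2)$. The cohomology of $\Gamma$ then commutes with direct limits, so by Shapiro's lemma the left side is $\HH^{\binom{n}{2}-j}(\Gamma;C(\oG))$. Apply \eqref{eqn:duality}.
\end{proof}

If $\oG$ is a closed subgroup of a profinite group $K$, then part (a) gives
\begin{equation}
\label{eqn:symbols}
\cH_0(\Gamma;M) = 0 \quad \Longleftrightarrow \quad \Hom_{\Gamma}(M,C(K)^{\ast}) = 0.
\end{equation}

\section{Removing the tame level}
\label{section:tame}

The goal of this section is the following proposition.

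\begin{proposition}
\label{proposition:tame}
Let $m \geq 3$ and $n = 2m-1$. If $\cH_0(\SL_m(\Z);\St_m) = 0$, then $\cH_0(\Gamma;\St_n) = 0$ for every arithmetic subgroup $\Gamma$ of $\SL_n(\Q)$.
\end{proposition}

We prove it in \S \ref{section:tameproof}, after two lemmas.

\subsection{Fixed vectors}

We embed $\SL_m$ in $\SL_n$ as the upper left block.

\begin{lemma}
\label{lemma:fixed}
Let $q \neq p$ be a prime, let $m \geq 1$, and let $n \geq 2m-1$. Every nonzero smooth representation $\pi$ of $\SL_n(\Q_q)$ over $k$ contains a nonzero vector fixed by $\SL_m(\Z_q)$.
\end{lemma}
\begin{proof}
We use induction on $m$. The case $m=1$ is trivial, so let $m \geq 2$. Let $U \cong \Q_q^{n-1}$ be generated by the $e_{in}(\Q_q)$ with $i<n$. The conjugates of $U$ generate $\SL_n(\Q_q)$, so we may assume that $U$ acts nontrivially.

We recall the Fourier analysis of smooth $U$-modules from \cite{BZ}. It applies over $k$, since $k$ contains $1/q$ and all $q$-power roots of unity. Identify the group $\widehat{U}$ of smooth characters of $U$ with the row vectors of length $n-1$. Each compact open $Z \subset \widehat{U}$ gives a projector $P_Z$ on $\pi$. These satisfy $P_Z P_{Z'} = P_{Z \cap Z'}$ and $g P_Z g^{-1} = P_{gZ}$ for $g \in \SL_{n-1}(\Q_q)$. The {\em stalk} $\pi_{\chi}$ at $\chi \in \widehat{U}$ is the quotient of $\pi$ by the vectors that are killed by $P_Z$ for some $Z \ni \chi$. It is a smooth representation of the stabilizer of $\chi$.

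Since $U$ acts nontrivially, some stalk at a nonzero $\chi$ is nonzero. The group $\SL_{n-1}(\Q_q)$ is transitive on nonzero row vectors, so we may take $\chi$ to be the $m$th standard one. Its stabilizer contains the copy of $\SL_{n-2}(\Q_q)$ on the indices other than $m$ and $n$. By induction, $\pi_{\chi}$ has a nonzero vector $\overline{v}$ fixed by $\SL_{m-1}(\Z_q)$. For some large $a$, this vector is also fixed by $e_{im}(q^a\Z_q)$ for all $i<m$.

Let $d$ be the diagonal matrix with entries $q^{-a}$ in position $m$, $q^a$ in position $n$, and $1$ elsewhere. Set $H = d\SL_m(\Z_q)d^{-1}$. The stabilizer $S$ of $\chi$ in $H$ is generated by the subgroups just listed, so it fixes $\overline{v}$. Lift $\overline{v}$ to $v \in \pi$, and let $H_0$ be an open normal subgroup of $H$ that fixes $v$.

Choose an $H$-invariant lattice $L \subset \widehat{U}$. Let $Z = \chi + q^b L$, and let $H_Z$ be the stabilizer of $Z$ in $H$. For $b$ large we have $H_Z \subset SH_0$, by compactness. Since the orbit $Sv$ is finite, for $b$ large we also have $P_Z(sv-v)=0$ for all $s \in S$. Thus $H_Z$ fixes $P_Zv$, and $P_Zv \neq 0$ because $\overline{v} \neq 0$. The distinct $H$-translates of $Z$ are disjoint, so
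\[w = \sum_{h \in H/H_Z} hP_Zv\]
satisfies $P_Zw = P_Zv \neq 0$. The vector $w$ is fixed by $H$, so $d^{-1}w$ is fixed by $\SL_m(\Z_q)$.
\end{proof}

\subsection{Modular symbols in rank two}

Set $R = \Z[1/p]$. We need the following special case of a theorem of Vaserstein \cite{Vaserstein}; see also \cite{Liehl}.

\begin{theorem}
\label{theorem:vaserstein}
For all $N \geq 1$, the groups $e_{12}(R)$ and $e_{21}(NR)$ generate a finite-index subgroup of $\SL_2(R)$.
\end{theorem}

\begin{lemma}
\label{lemma:ranktwo}
Let $\Delta$ have finite index in $\SL_2(\Z)$. Let $W$ be a $k[\Delta]$-module in which no nontrivial unipotent element fixes a nonzero vector. Let $N$ be prime to $p$ and let $\theta\colon R^2 \to \Z/N$ be $R$-linear. Suppose that $\psi \in \Hom_{\Delta}(\St_2,W)$ satisfies $\psi[v,w]=0$ for every $R$-basis $(v,w)$ of $R^2$ with $\theta(v)=0$. Then $\psi=0$.
\end{lemma}
\begin{proof}
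By the Euclidean algorithm, we can change the basis of $\Z^2$ so that $\theta(e_1)=0$. Let $E$ be the group generated in Theorem \ref{theorem:vaserstein}. It preserves $\theta$, so $\psi[ge_1,ge_2]=0$ for all $g \in E$. If $g'$ is obtained from $g$ by right multiplication by a generator, then the bases $(ge_1,ge_2)$ and $(g'e_1,g'e_2)$ share a vector, so $\psi[ge_1,g'e_1]=0$. By induction on word length, $\psi[e_1,ge_1]=0$ for all $g \in E$.

Now let $v \in \Q^2$ be nonzero. Since $\Delta \cap E$ has finite index in $\SL_2(\Z)$, it contains a nontrivial unipotent element $u$ that fixes $v$. We have
\[u\,\psi[e_1,v] = \psi[ue_1,v] = \psi[e_1,v] - \psi[e_1,ue_1] = \psi[e_1,v].\]
Therefore $\psi[e_1,v]=0$. The classes $[e_1,v]$ span $\St_2$.
\end{proof}

\subsection{The proof of Proposition \ref{proposition:tame}}
\label{section:tameproof}

\begin{proof}[Proof of Proposition \ref{proposition:tame}]
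Set $W = C(\SL_n(\Z_p))^{\ast}$ and
\[\pi = \bigcup_{p \nmid N} \Hom_{\Gamma_n(N)}(\St_n,W).\]
It is enough to show that $\pi=0$. Indeed, \eqref{eqn:symbols} and Lemma \ref{lemma:basic}(b) then give the proposition for all principal congruence subgroups. Every arithmetic $\Gamma$ contains one of these \cite{BLS,Mennicke}, and by \eqref{eqn:symbols} with $K=\oG$ the conclusion passes to $\Gamma$. So assume that $\pi \neq 0$.

\p{Step 1} {\em There are an $N$ prime to $p$ and a nonzero $\phi \in \pi$ that is equivariant for the group $\Delta_N$ of all matrices in $\SL_n(\Z)$ whose last $n-m$ rows agree modulo $N$ with those of the identity.}

The group $\SL_n(\Z_{(p)})$ acts on $\Hom_k(\St_n,W)$ and preserves $\pi$. By strong approximation, it is dense in the restricted product of the groups $\SL_n(\Q_q)$ with $q \neq p$. The $\Gamma_n(N)$ with $p \nmid N$ form a neighborhood basis of the identity for the induced topology. The action on $\pi$ therefore extends to a smooth action of the restricted product.

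Let $Q \subset \SL_n$ be the group of matrices whose last $n-m$ rows are those of the identity. In any smooth representation of $\SL_n(\Q_q)$, take a vector fixed by $\SL_m(\Z_q)$ and translate it by $\mathrm{diag}(q^{-a(n-m)}1_m,\,q^{am}1_{n-m})$. For $a$ large, the result is fixed by $Q(\Z_q)$. So Lemma \ref{lemma:fixed} provides nonzero $Q(\Z_q)$-fixed vectors.

A nonzero vector of $\pi$ is fixed by $\SL_n(\Z_q)$ for all $q \neq p$ outside a finite set $\Sigma$. Apply the previous paragraph at the primes in $\Sigma$ one at a time, each time to the subspace fixed by the groups already arranged at the other primes. We obtain a nonzero $\phi$ that is fixed by $Q(\Z_q)$ for $q \in \Sigma$ and by $\SL_n(\Z_q)$ for the other $q \neq p$. By smoothness, $\phi$ is also fixed by the principal congruence subgroup of some level $N$ that is a product of primes in $\Sigma$. Since $Q(\Z_q) \to Q(\Z_q/N)$ is onto, $\phi$ is $\Delta_N$-equivariant.

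\medskip
Let $\theta_1,\ldots,\theta_{n-m}\colon R^n \to \Z/N$ be the last $n-m$ coordinates modulo $N$. Thus $\Delta_N$ is their common stabilizer in $\SL_n(\Z)$. For $0 \leq s \leq n-m$, set $L_s = \ker\theta_1 \cap \cdots \cap \ker\theta_s$, so $L_0=R^n$. Consider the statement
\begin{itemize}
\item[$(\ast_s)$] $\phi[v_1,\ldots,v_n]=0$ for every $R$-basis of $R^n$ with at least $n-s$ of its vectors in $L_s$.
\end{itemize}
By the Ash--Rudolph theorem, $(\ast_0)$ implies that $\phi=0$. The next two steps will therefore give a contradiction.

\p{Step 2} {\em The statement $(\ast_{n-m})$ holds.}

Suppose that $v_1,\ldots,v_m \in L_{n-m}$. Let $\SL_m(\Z)$ act on $R^n$ through its standard action on the basis vectors $v_1,\ldots,v_m$, fixing $v_{m+1},\ldots,v_n$. This action preserves every $\theta_i$. The change of basis matrix lies in $\GL_n(R)$, so for $a$ large the subgroup $\Gamma_m(p^a)$ acts by integer matrices. It then acts by elements of $\Delta_N$. Hence
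\[x \longmapsto \phi(x \cdot [v_{m+1},\ldots,v_n])\]
is a $\Gamma_m(p^a)$-equivariant map $\St_m \to W$. By hypothesis and Lemma \ref{lemma:basic}(b), we have $\cH_0(\Gamma_m(p^a);\St_m)=0$. By \eqref{eqn:symbols}, the map is zero.

\p{Step 3} {\em For $s \geq 1$, the statement $(\ast_s)$ implies $(\ast_{s-1})$.}

Suppose that $v_1,\ldots,v_{n-s+1} \in L_{s-1}$. We use induction on the number $e$ of these vectors on which $\theta_s$ is nonzero. If $e \leq 1$, then $(\ast_s)$ applies. Otherwise we may assume that $\theta_s(v_1)$ and $\theta_s(v_2)$ are nonzero. Identify $R^2$ with $Rv_1+Rv_2 \subset L_{s-1}$, and define $\psi\colon \St_2 \to W$ by
\[\psi(x) = \phi(x \cdot [v_3,\ldots,v_n]).\]
As in Step 2, for $a$ large the group $\Gamma_2(Np^a)$ acts by elements of $\Delta_N$, so $\psi$ is $\Gamma_2(Np^a)$-equivariant. If $(v,w)$ is a basis of $Rv_1+Rv_2$ with $\theta_s(v)=0$, then $(v,w,v_3,\ldots,v_n)$ has a smaller value of $e$, so $\psi[v,w]=0$. Lemmas \ref{lemma:basic}(c) and \ref{lemma:ranktwo} now give $\psi=0$. In particular, $\phi[v_1,\ldots,v_n]=0$.
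\end{proof}

\section{A linear range of degrees}
\label{section:range}

In \S \ref{section:koszul} we pass from degree zero to a linear range, and in \S \ref{section:reductionproof} we prove Theorem \ref{theorem:reduction}.

\subsection{The Steinberg monoid}
\label{section:koszul}

Following \cite{MNP}, a {\em $\mathrm{VB}$-module} is a functor from finite-dimensional $\Q$-vector spaces and isomorphisms to $k$-vector spaces. We write $M_n$ for the part of $M$ in {\em degree} $n$, meaning the part supported on spaces of dimension $n$. We identify it with the $\GL_n(\Q)$-module $M(\Q^n)$. The product
\[(M \ast M')(V) = \bigoplus_{V = V_1 \oplus V_2} M(V_1) \otimes M'(V_2)\]
is exact in each variable. The Steinberg modules form a monoid $\St$ for this product, with ideals $\St_{\geq r}$. For a left $\St$-module $M$, let $\Tor_i(M)$ be the homology of the reduced bar complex
\[B_i(M) = (\St_{\geq 1})^{\ast i} \ast M.\]

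\begin{theorem}[{Miller--Nagpal--Patzt \cite[Theorem 3.2]{MNP}}]
\label{theorem:koszul}
The monoid $\St$ is Koszul. That is, for the trivial module $k = \St/\St_{\geq 1}$, each $\Tor_i(k)$ is supported in degree $i$.
\end{theorem}

The following consequence is standard.

\begin{lemma}
\label{lemma:linear}
For $r \geq 0$, the module $\Tor_i(\St_{\geq r})$ is supported in degrees between $r$ and $r+i$. Moreover, $\Tor_0(\St_{\geq r}) = \St_r$.
\end{lemma}
\begin{proof}
The lower bound is clear, and the last claim follows from the upper bound. We prove the upper bound by induction on $r$. It holds for the free module $\St_{\geq 0}$. For the inductive step, use the exact sequence
\[\Tor_{i+1}(\St_r) \longrightarrow \Tor_i(\St_{\geq r+1}) \longrightarrow \Tor_i(\St_{\geq r}).\]
Its first term is $\Tor_{i+1}(k) \ast \St_r$, which lies in degree $r+i+1$ by Theorem \ref{theorem:koszul}.
\end{proof}

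\begin{definition}
For a $\GL_n(\Q)$-module $M$, let $\delta(M)$ be the least $j \geq 0$ such that $\cH_j(\Gamma;M) \neq 0$ for some arithmetic subgroup $\Gamma$ of $\SL_n(\Q)$. If there is no such $j$, set $\delta(M)=\infty$.
\end{definition}

\begin{lemma}
\label{lemma:product}
If $M$ and $M'$ are each supported in a single degree, then $\delta(M \ast M') \geq \delta(M)+\delta(M')$.
\end{lemma}
\begin{proof}
Let $\Gamma \subset \SL(V)$ be arithmetic. By Shapiro's lemma, $\cH_j(\Gamma;(M \ast M')(V))$ is a direct sum of groups
\[\HH_j(\Delta;M(V_1) \otimes M'(V_2) \otimes C(\oG)),\]
where $\Delta$ is the stabilizer in $\Gamma$ of an ordered splitting $V = V_1 \oplus V_2$. The groups $\Delta_i = \Delta \cap \SL(V_i)$ are arithmetic, and $\Delta_1 \times \Delta_2$ is normal in $\Delta$. By the Hochschild--Serre spectral sequence, it is enough to prove vanishing for $j<\delta(M)+\delta(M')$ with $\Delta$ replaced by $\Delta_1 \times \Delta_2$. As a module for this group, $C(\oG)$ is a direct sum of copies of $C(\overline{\Delta}_1) \otimes C(\overline{\Delta}_2)$, by Lemma \ref{lemma:basic}(a). The K\"unneth formula completes the proof.
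\end{proof}

\begin{proposition}
\label{proposition:range}
Suppose that $\delta(\St_r) \geq 1$ for some $r \geq 1$. Then $\delta(\St_n) \geq \lfloor (n+1)/(r+1) \rfloor$ for all $n \geq 0$.
\end{proposition}
\begin{proof}
Set $f(n) = \lfloor (n+1)/(r+1) \rfloor$ and use induction on $n$. For $n<r$ we have $f(n)=0$, so let $n \geq r$. The degree $n$ part of the bar resolution $\St \ast B_{\bullet}(\St_{\geq r})$ is a finite resolution of $\St_n$ by $\GL_n(\Q)$-modules. Its differential does not lower the degree $s$ of the first factor, so $s$ defines a finite filtration. The homology of the associated graded complex consists of the modules
\[\St_s \ast \Tor_i(\St_{\geq r})_{n-s}, \quad \text{in homological degree $i$}.\]
By the hyperhomology spectral sequence, it is enough to show that $i+\delta \geq f(n)$ for each of them. By Lemma \ref{lemma:linear}, we only need to consider $s \geq 0$ with $n-r-i \leq s \leq n-r$.

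If $i=0$, the module is $\St_{n-r} \ast \St_r$. By Lemma \ref{lemma:product} and induction, it has $\delta \geq f(n-r)+1 \geq f(n)$. If $i \geq 1$, the same argument gives
\[i+\delta \geq i+f(s) = f(s+i(r+1)) \geq f(n+(i-1)r) \geq f(n). \qedhere\]
\end{proof}

\subsection{The proof of Theorem \ref{theorem:reduction}}
\label{section:reductionproof}

\begin{proof}[Proof of Theorem \ref{theorem:reduction}]
Set $\nu = \binom{n}{2}$ and $c = \lfloor (n+1)/(2m) \rfloor$.

\p{Vanishing}
By Lemma \ref{lemma:basic}(d), the hypothesis says that $\cH_0(\SL_m(\Z);\St_m)=0$. Proposition \ref{proposition:tame} gives $\delta(\St_{2m-1}) \geq 1$, and Proposition \ref{proposition:range} then gives $\delta(\St_n) \geq c$. Using Lemma \ref{lemma:basic}(d) again, we get $\CH^i(\Gamma;\F_p)=0$ for $i>\nu-c$.

By induction on $s$, the same holds with coefficients in $\Z/p^s$, and hence with coefficients in $\Q_p/\Z_p$. The Pontryagin dual of $\varinjlim_r \HH^i(\Gamma(p^r);\Q_p/\Z_p)$ is $\CH_i(\Gamma;\Z_p)$, so this vanishes too.

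\p{Growth}
Replacing $\Gamma$ by some $\Gamma(p^r)$ with $r \geq 2$, we may assume that its closure $K$ is a principal congruence subgroup of $\SL_n(\Z_p)$. It is then a uniform pro-$p$ group of dimension $n^2-1$. The ring $\F_p[[K]]$ is a Noetherian domain \cite[Chapter 7]{DDMS}. Let $D$ be its skew field of fractions, and set $\beta_i = \dim_D \HH_i(\Gamma;D)$. Since $D$ is flat, $\beta_i$ is the rank of $\HH_i(\Gamma;\F_p[[K]])$, which is the dual of $\CH^i(\Gamma;\F_p)$. A theorem of Harris \cite{Harris}, in the form given in \cite{BLLS}, says that
\[\dim \HH_i(\Gamma(p^r);\F_p) = \beta_i\,[\Gamma:\Gamma(p^r)] + O\left([\Gamma:\Gamma(p^r)]^{\,1-\frac{1}{n^2-1}}\right).\]
We have just proved that $\beta_i=0$ for $i>\nu-c$. It remains to prove this for $i \leq n-2+c$.

For the rest of the proof, take coefficients and tensor products over $\F_p$. The group $\HH^i(\Gamma;D)$ is the $D$-dual of $\HH_i(\Gamma;D)$. By Borel--Serre duality, we therefore have $\HH_j(\Gamma;\St_n \otimes D)=0$ for $j<c$. The simplicial chains of the Tits building form an exact sequence
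\[0 \longrightarrow \St_n \longrightarrow C_{n-2} \longrightarrow \cdots \longrightarrow C_0 \longrightarrow \F_p \longrightarrow 0.\]
The stabilizer in $\Gamma$ of a simplex has a nontrivial abelian normal subgroup $A$, namely its intersection with the center of the unipotent radical. For $1 \neq u \in A$, the element $u-1$ is invertible on $D$ and acts as zero on $\HH_{\ast}(A;D)$. So this homology vanishes. By the Hochschild--Serre spectral sequence and Shapiro's lemma, $\HH_{\ast}(\Gamma;C_s \otimes D)=0$ for all $s \geq 0$. It follows that
\[\HH_i(\Gamma;D) \cong \HH_{i-n+1}(\Gamma;\St_n \otimes D),\]
and this is zero for $i \leq n-2+c$.
\end{proof}

\section{The calculation in rank three}
\label{section:rankthree}

We finish by proving Proposition \ref{proposition:rankthree}. In \S \ref{section:leading} we reduce it to a finite system of linear equations. We solve that system for $p=2$ in \S \ref{section:two} and for $p=3$ in \S \ref{section:three}.

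\subsection{Leading terms}
\label{section:leading}

Let $\Gamma = \Gamma_3(p)$, let $K$ be its closure, and let $\fg = \mathfrak{sl}_3(\F_p)$. The dual of $C(K)$ is the completed group ring $\Omega = k[[K]]$. By Lemma \ref{lemma:basic} and \eqref{eqn:symbols}, we must show that every $\Gamma$-equivariant map $\phi\colon \St_3 \to \Omega$ is zero.

Filter $\Omega$ by the closed powers $I^t$ of its augmentation ideal. These have trivial intersection, since $K$ is a pro-$p$ group. Suppose that $\phi \neq 0$, and let $t$ be maximal with $\phi(\St_3) \subset I^t$. The {\em leading term} of $\phi$ is the map
\[\ophi\colon \St_3 \longrightarrow I^t/I^{t+1} \subset \gr\Omega.\]
It is nonzero and $\Gamma$-invariant. We will see that the Frattini quotient of $K$ is $\fg$, via $1+pX \mapsto X$. Thus $I/I^2 = \fg \otimes_{\F_p} k$. Write $\widehat{X}$ for the element of $\gr\Omega$ given by $X \in \fg$. For $g_i = 1+pX_i \in \Gamma$ and $x_i \in \St_3$, equivariance of $\phi$ gives
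\begin{equation}
\label{eqn:leading}
\sum_i (g_i-1)x_i = 0 \quad \Longrightarrow \quad \sum_i \widehat{X}_i\,\ophi(x_i) = 0.
\end{equation}
We will show that these equations force $\ophi=0$. In both cases, $\gr\Omega$ is free of finite rank over a central polynomial ring. A map between finite free modules over a domain is injective if it becomes injective after some specialization to a field. We may therefore set the polynomial variables equal to convenient elements of $k$.

\subsection{\texorpdfstring{The prime $2$}{The prime 2}}
\label{section:two}

\begin{lemma}
\label{lemma:clifford}
Let $p=2$. Then $K$ has Frattini quotient $\fg$, and $\gr\Omega$ is free of finite rank over a central subring $\Sym(\fg \otimes_{\F_2} k)$. Writing $z(X)$ for the generator of this subring given by $X \in \fg$, we have
\[\widehat{X}^{\,2} = z(X+X^2) \quad \text{and} \quad \widehat{X}\widehat{Y}+\widehat{Y}\widehat{X} = z([X,Y]) \qquad (X,Y \in \fg).\]
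\end{lemma}
\begin{proof}
By a theorem of Jennings and Quillen, $\gr\Omega$ is the restricted enveloping algebra of $\bigoplus_t (D_t/D_{t+1}) \otimes_{\F_2} k$; see \cite{Quillen} and \cite[Chapters 11--12]{DDMS}. Here $D_1=K$ and $D_t = D_{\lceil t/2 \rceil}^2 \prod_{i+j=t}[D_i,D_j]$.

Let $K_e \subset \SL_3(\Z_2)$ be the principal congruence subgroup of level $2^e$. We have $[K_e,K_f] \subset K_{e+f}$. For $e \geq 2$, the group $K_e$ is uniform and $K_e^2 = K_{e+1}$. The elements $e_{ij}(2)^2$ and $[e_{ij}(2),e_{ji}(2)]$ span $K_2/K_3$, so $D_2=K_2$. By induction, $D_t = K_{1+\lceil \log_2 t \rceil}$.

The Lie algebra thus has one copy of $\fg$ in each degree $2^s$. The copies with $s \geq 1$ are central, and squaring maps each isomorphically to the next. They therefore generate a polynomial ring on the copy in degree $2$. The formulas come from $(1+2X)^2 = 1+4(X+X^2)$, and freeness from the Poincar\'e--Birkhoff--Witt theorem.
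\end{proof}

\begin{proof}[Proof of Proposition \ref{proposition:rankthree} for $p=2$]
Two bases of $\Z^3$ that agree modulo $2$ differ by an element of $\Gamma$, after possibly negating one vector. So $\ophi$ defines a function $\ophi(a,b,c)$ on unordered bases of $\F_2^3$. By the Ash--Rudolph theorem, it is enough to show that this function is zero. It satisfies
\begin{gather}
\ophi(a,b,c) + \ophi(a,a+b,c) + \ophi(a+b,b,c) = 0, \label{eqn:threeterm}\\
\widehat{X}\,\ophi(a,b,c) = 0, \quad \text{where $X$ is the projection onto $\langle b,c \rangle$ along $a$}. \label{eqn:reflection}
\end{gather}
To get \eqref{eqn:reflection}, lift the basis to $\Z^3$. The matrix that negates the lifts of $b$ and $c$ lies in $\Gamma$ and fixes the apartment class, so \eqref{eqn:leading} applies.

For an ordered basis $(a,b,c)$, let $N(a,b;c) \in \fg$ be the rank one matrix that sends both $a$ and $b$ to $a+b$ and kills $c$. Set $N' = N(e_1,e_2;e_3)$ and $N'' = N(e_1,e_3;e_2)$. These two matrices and the six $E_{ij}$ with $i \neq j$ form a basis of $\fg$. We specialize by setting $z(N')=z(N'')=0$ and $z(E_{ij}) = z_{ij}$. Here the $z_{ij} \in k$ are chosen to be linearly independent over $\F_2$ and to satisfy
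\begin{equation}
\label{eqn:cubic}
z_{12}z_{23}z_{31} + z_{21}z_{13}z_{32} \neq 0.
\end{equation}
Since $N'+N''$ has rank two, $N'$ and $N''$ are the only rank one matrices in $\fg$ on which $z$ vanishes. We show that \eqref{eqn:threeterm} and \eqref{eqn:reflection} have no nonzero solution in the specialized algebra.

Let $x = \ophi(e_1,e_2,e_3)$ and $y = \ophi(e_1,e_1+e_2,e_3)$, and let $X = E_{22}+E_{33}$. Our equations give
\[\widehat{X}x = 0, \qquad (\widehat{X}+\widehat{E}_{12})y = 0, \qquad (\widehat{X}+\widehat{E}_{21})(x+y) = 0.\]
Adding these and applying Lemma \ref{lemma:clifford}, we find that
\begin{equation}
\label{eqn:transport}
(\widehat{E}_{12}+\widehat{E}_{21})\,y = \widehat{E}_{21}\,x, \qquad \text{where } (\widehat{E}_{12}+\widehat{E}_{21})^2 = z(N').
\end{equation}
The same calculation works in any basis, and shows the following:
\begin{equation}
\label{eqn:propagate}
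\text{if $\ophi(a,b,c)=0$ and $N(a,b;c) \notin \{N',N''\}$, then all terms of \eqref{eqn:threeterm} vanish.}
\end{equation}

We next show that $x=0$. Since $z(N')=0$, equation \eqref{eqn:transport} shows that $x$ is killed by
\[\widehat{E}_{21}(\widehat{E}_{12}+\widehat{E}_{21})\widehat{E}_{21} = z(E_{11}+E_{22})\widehat{E}_{21} + z_{21}(\widehat{E}_{12}+\widehat{E}_{21}) = z_{12}\widehat{E}_{21} + z_{21}\widehat{E}_{12}.\]
In the same way, $x$ is killed by $z_{13}\widehat{E}_{31} + z_{31}\widehat{E}_{13}$. The commutator of these two elements is the nonzero scalar \eqref{eqn:cubic}, so $x=0$.

Finally, let $H = \langle e_2,e_3 \rangle$. Neither $N'$ nor $N''$ has image in $H$. So by \eqref{eqn:propagate}, for fixed $a \notin H$ the value $\ophi(a,b,c)$ vanishes for all bases $(b,c)$ of $H$ as soon as it vanishes for one. This applies to $a=e_1$. Given a nonzero $b \in H$, complete it to a basis $(b,c)$ of $H$ with $\{b,c\} \neq \{e_2,e_3\}$. Then $N(e_1,b;c) \notin \{N',N''\}$, so \eqref{eqn:propagate} gives $\ophi(e_1+b,b,c)=0$. Thus $\ophi$ vanishes on every basis with two vectors in $H$. The sum of two vectors outside $H$ lies in $H$, so \eqref{eqn:threeterm} reduces all other bases to these.
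\end{proof}

\subsection{\texorpdfstring{The prime $3$}{The prime 3}}
\label{section:three}

Let $p=3$. Now $K$ is uniform, so $\gr\Omega = \Sym(\fg_k)$ with $\fg_k = \fg \otimes_{\F_3} k$ \cite[Chapter 7]{DDMS}. Let $\Phi$ be the space of $\Gamma$-invariant functionals $\St_3 \to k$. By Lee--Szczarba \cite{LS} (see also \cite{MPP}), reduction modulo $3$ identifies $\Phi$ with the dual of the Steinberg module of $\SL_3(\F_3)$. Thus $\Phi$ has dimension $27$, and it is spanned by the functionals that read off the coefficient of a complete flag in $\F_3^3$. Let $U \subset \SL_3$ be the upper unitriangular group. The $U(\F_3)$-invariants in $\Phi$ are spanned by the functional of the standard flag.

An element $\xi \in \fg_k^{\ast}$ gives a homomorphism $\Gamma \to \fg \to k$, which we also call $\xi$. Say that $\varphi \in \Phi$ {\em deforms along $\xi$} if it is the reduction of an equivariant map $\St_3 \to k[\epsilon]/(\epsilon^2)$, where $g \in \Gamma$ acts on the target by $1+\epsilon\xi(g)$. This means that $(g-1)x \mapsto \xi(g)\varphi(x)$ extends to a linear functional on $\St_3$. Equivalently, $\varphi$ satisfies the equations \eqref{eqn:leading} specialized at $\xi$. So it is enough to find a $\xi$ along which no nonzero $\varphi \in \Phi$ deforms.

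\subsubsection{Cup products}

Consider pairs $(v,F)$ of a nonzero vector and a nonzero covector of $k^3$ with $F(v)=0$. Each such pair equals $(ge_1,e_3^{\ast}g^{-1})$ for some $g \in \SL_3(k)$, which is unique modulo $U(k)$. Set
\[\omega_0 = E_{12} \wedge E_{13} \wedge E_{23} \quad \text{and} \quad \omega_{v,F} = g\,\omega_0 \in \textstyle\bigwedge^3 \fg_k.\]
Let $\cV$ be the span of the $\omega_{v,F}$. It is a representation of the algebraic group $\SL_3$. For a basis $(a_1,a_2,a_3)$ of $\F_3^3$, write $v = \sum v_ia_i$ and $F_i = F(a_i)$, and define
\begin{equation}
\label{eqn:flagformula}
\varphi_{v,F}[a_1,a_2,a_3] = \det\begin{pmatrix} v_1^2 & v_2^2 & v_3^2 \\ 1 & 1 & 1 \\ F_1^2 & F_2^2 & F_3^2 \end{pmatrix}.
\end{equation}

\begin{lemma}
\label{lemma:cup}
Each $\varphi_{v,F}$ lies in $\Phi$, and there is an $\SL_3(\F_3)$-equivariant isomorphism $\omega\colon \Phi \to \cV$ with $\omega(\varphi_{v,F}) = \omega_{v,F}$. If $\varphi$ deforms along $\xi$, then the contraction $\iota_{\xi}\,\omega(\varphi)$ is zero.
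\end{lemma}
\begin{proof}
By \eqref{eqn:duality}, the space $\Phi$ is dual to $\HH^3(\Gamma;k)$. Define an equivariant map $\omega\colon \Phi \to \bigwedge^3\fg_k$ by
\[\omega(\varphi)(\eta_1,\eta_2,\eta_3) = \varphi(\eta_1 \cup \eta_2 \cup \eta_3) \qquad (\eta_i \in \fg_k^{\ast}).\]
Let $M$ be the dual of the $\Gamma$-module $k[\epsilon]/(\epsilon^2)$. If $\varphi$ deforms along $\xi$, then it factors through $\HH^3(\Gamma;k) \to \HH^3(\Gamma;M)$. This map kills $\xi \cup \HH^2(\Gamma;k)$, so $\iota_{\xi}\,\omega(\varphi)=0$.

Suppose that $(v,F)$ is defined over $\F_3$. The first and last rows in \eqref{eqn:flagformula} then record the supports of $v$ and $F$, which cannot meet in exactly one index. The determinant vanishes unless both supports are single indices, and in that case it is the appropriate sign. So $\varphi_{v,F}$ is the functional of the flag $\langle v \rangle \subset \ker F$.

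The group $\Gamma \cap U$ is a central extension of $\Z^2$ by $\Z$. The coordinates $(1,2)$ and $(2,3)$ on $\fg$ give a basis of $\HH^1(\Z^2;k)$, and the coordinate $(1,3)$ is nonzero on the center. By Leray--Hirsch, their product is nonzero in $\HH^3(\Gamma \cap U;k)$. Evaluation on the fundamental class of $\Gamma \cap U$ is therefore a $U(\F_3)$-invariant element of $\Phi$ that $\omega$ sends to a nonzero multiple of $\omega_0$. After rescaling $\omega$, we get $\omega(\varphi_{v,F}) = \omega_{v,F}$ for all pairs defined over $\F_3$.

To extend this to all pairs, let $\cP$ be the space of forms of bidegree $(2,2)$ in $(v,F)$, modulo multiples of $F(v)$. It has dimension $36-9=27$. The values of $\varphi_{v,F}$ lie in $\cP$ as functions of $(v,F)$. So do the coordinates of $\omega_{v,F}$: they are regular and of bidegree $(2,2)$ on an open subset of the normal quadric $F(v)=0$ whose complement has codimension $2$. Both $\varphi_{v,F}$ and $\omega_{v,F}$ thus depend linearly on the evaluation functional $\mathrm{ev}_{v,F} \in \cP^{\ast}$. Since the $\varphi_{v,F}$ defined over $\F_3$ span the $27$-dimensional space $\Phi$, the corresponding evaluations span $\cP^{\ast}$.

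It follows that $\varphi_{v,F} \in \Phi$ and $\omega(\varphi_{v,F}) = \omega_{v,F}$ for all pairs, and that $\omega(\Phi) = \cV$. Finally, $\omega$ is injective because the Steinberg module of $\SL_3(\F_3)$ is irreducible over $k$.
\end{proof}

\begin{lemma}
\label{lemma:contraction}
Let $\xi(X) = \tr(\Xi X)$, where $\Xi$ is a matrix over $k$ with three distinct eigenvalues. The kernel of $\iota_{\xi}$ on $\cV$ is spanned by the six vectors $\omega_{v,F}$ in which $v$ and $F$ are right and left eigenvectors of $\Xi$ with different eigenvalues.
\end{lemma}
\begin{proof}
We may assume that $\Xi$ is diagonal. Then $\xi$ kills the root vectors, and it is nonzero on each $H_{ij} = E_{ii}-E_{jj}$ with $i \neq j$. The contraction preserves weights and kills the six vectors in question, which are the Weyl group translates of $\omega_0$. Since $\dim\cV = 27$, it is enough to find $21$ vectors in $\cV$ with independent contractions. Let $\fg_k$ act on $\cV$. Modulo wedge products of three root vectors, we have
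\begin{align*}
E_{21}\,\omega_0 &\equiv -H_{12} \wedge E_{13} \wedge E_{23},\\
E_{32}\,\omega_0 &\equiv -H_{23} \wedge E_{12} \wedge E_{13},\\
E_{32}E_{21}\,\omega_0 &\equiv H_{12} \wedge E_{12} \wedge E_{23} - H_{12} \wedge H_{23} \wedge E_{13},\\
E_{21}E_{32}\,\omega_0 &\equiv -H_{23} \wedge E_{12} \wedge E_{23} - H_{12} \wedge H_{23} \wedge E_{13},\\
\tfrac{1}{2}E_{31}E_{31}\,\omega_0 &\equiv -H_{13} \wedge (s_{12}+s_{23}), \qquad \text{where $s_{ij} = E_{ij} \wedge E_{ji}$}.
\end{align*}
The first two vectors have nonzero contractions. Their weights are $(1,1,-2)$ and $(2,-1,-1)$, so their Weyl group translates give $6$ vectors. The next two have weight $(1,0,-1)$, and their contractions are independent because $\xi(H_{12})+\xi(H_{23}) \neq 0$. Their translates give $12$ vectors. The last vector and its cyclic translates have weight zero. Their contractions are nonzero multiples of $s_{12}+s_{23}$, $s_{23}+s_{31}$ and $s_{31}+s_{12}$, which are independent in characteristic $3$. This gives the last $3$ vectors.
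\end{proof}

\subsubsection{The six remaining functionals}

\begin{proof}[Proof of Proposition \ref{proposition:rankthree} for $p=3$]
Identify $\F_3^3$ with the field $\F_{27} = \F_3[\tau]/(\tau^3-\tau-1)$, using the basis $1,\tau,\tau^2$. Let $\Xi$ be multiplication by $\tau$, and let $\xi(X) = \tr(\Xi X)$. By Lemmas \ref{lemma:cup} and \ref{lemma:contraction}, the functionals that deform along $\xi$ form a subspace of the span of the six $\varphi_{v,F}$ with
\[v = (s^{-1},s,1), \qquad F = (1,t,t^2), \qquad s^3 = s+1, \qquad t = s \pm 1.\]
This subspace is preserved by the norm one subgroup of $\F_{27}^{\times}$, which has order $13$ and fixes $\xi$. The subgroup acts on the six functionals by the characters with exponents $2(3^i-3^j)$, where $i \neq j$ lie in $\{0,1,2\}$. These exponents are $\pm 4$, $\pm 12$ and $\pm 16$, which are distinct modulo $13$. So it is enough to show that none of the six deforms.

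The modular curve of level $3$ is a sphere with four punctures. There are thus primitive vectors $c_1,\ldots,c_4 \in \Z^2$, representing the four lines in $\F_3^2$, such that the elements
\[u_i(x) = x + 3\det(c_i,x)\,c_i\]
of $\Gamma_2(3)$ satisfy $u_1u_2u_3u_4=1$. For any nonzero $b \in \Q^2$, we have the following identity in $\St_2$:
\[\sum_{i=1}^4 u_1 \cdots u_{i-1}(u_i-1)[c_i,b] = \sum_{i=1}^4 u_1 \cdots u_{i-1}[b,u_ib] = 0.\]
Multiply it by $[e_3]$. If $\varphi$ deforms along $\xi$, we obtain
\begin{equation}
\label{eqn:cusps}
\sum_{i=1}^4 \xi(u_i)\,\varphi[c_i,b,e_3] = 0.
\end{equation}
Since $\Xi e_1 = e_2$ and $\Xi e_2 = e_3$, the number $\xi(u_i)$ is the square of the first coordinate of $c_i$. In particular, $\sum \xi(u_i) = 3 = 0$.

Now take $\varphi = \varphi_{v,F}$. For $a = (x,y) \in \F_3^2$, set
\[d(a) = s^{-1}y - sx, \qquad f(a) = x+ty, \qquad h(a) = t^4d(a)^2 - d(a)^2f(a)^2 + f(a)^2.\]
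Expanding \eqref{eqn:flagformula} gives $\varphi[a,b,e_3] = h(b)-h(a)$. So \eqref{eqn:cusps} says that $\sum_{y \in \F_3} h(1,y)=0$. Equivalently, the coefficients of $y^2$ and $y^4$ in $h(1,y)$ add up to zero. Using $t^4 = t^2+t$ and $s^2-1 = s^{-1}$, we compute that their sum is
\[\frac{t^4-t^2-1}{s^2} + t + t^2(1-s^2) = \frac{t-1+st(s-t)}{s^2}.\]
The numerator is $-s^2$ if $t=s+1$, and it is $s^2+1$ if $t=s-1$. Both are nonzero, because $s$ has degree $3$ over $\F_3$. Hence no $\varphi_{v,F}$ among the six deforms along $\xi$.
\end{proof}

\end{document}
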